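\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}

\title[The Tsen Lang theorem and codimension]{The Tsen Lang theorem with codimension in place of the number of equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Suppose that $K$ has transcendence degree $n$ over an algebraically closed field. By theorems of Tsen, Lang and Nagata, $r$ forms of degree $d$ in more than $rd^n$ variables have a nontrivial common zero over $K$. We show that $r$ can be replaced by the height of the ideal of the forms, however many forms there are, and with no assumption on the singularities or the characteristic. The bound is sharp. We prove the corresponding sharp statement over perfect pseudo algebraically closed fields and over large finite fields. Over an arbitrary perfect field, we show that replacing the number of equations by the height costs at most a factor of $d^2$.
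\end{abstract}

\maketitle

\section{Introduction}
Suppose that $K$ is a field and $V\subset \AA_K^N$ is the zero set of $r$ forms of positive degrees at most $d$. We will say that $V$ is a cone defined in degree $d$, and that $V$ is anisotropic if $V(K)=\{0\}$ (our conventions are collected in Section \ref{SecN}). If $K$ has transcendence degree $n$ over an algebraically closed field and $N>rd^n$, then $V$ has a nonzero rational point (Tsen \cite{Ts}, Lang \cite{L}, Nagata \cite{N}). Chevalley \cite{Ch} proved the same for finite fields when $N>rd$, and Greenberg \cite{G} treated fields of Laurent series.

The number $r$ depends on the presentation of $V$. The geometric quantity is the codimension $e=N-\dim V$, which is at most $r$ and is often far smaller. In this paper we consider the problem of whether $r$ can be replaced by $e$ in these theorems. As far as we know, this has been open even if $d^n$ is replaced by an unspecified function of $d$ and $n$. It does not help to choose $e$ of the equations, since the rational points which this produces may all lie outside of $V$.

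We first give two examples. The first has a small codimension and many equations.

\begin{Example}\label{Ex1} Let $E$ be a separable extension of $K$ of degree $d$, and identify $K^{ed}$ with $E^e$. Let $V$ be defined by the coefficients of the polynomial ${\rm Norm}_{E/K}(y_1x_1+\cdots+y_ex_e)$ in $y_1,\ldots,y_e$. These are $\binom{d+e-1}{d}$ forms of degree $d$ in $N=ed$ variables. Over $\overline K$, the cone $V$ is a union of $d$ conjugate linear spaces of codimension $e$. It is anisotropic over $K$.
\end{Example}

The second is the classical construction of normic forms. It shows which bound is to be hoped for.

\begin{Example}\label{Ex2} Let $K=k(t_1,\ldots,t_n)$ and
$$
\Phi=\sum_{0\le i_1,\ldots,i_n<d}t_1^{i_1}\cdots t_n^{i_n}x_{i_1\ldots i_n}^d.
$$
At a point of $K^{d^n}$, the nonzero terms of $\Phi$ have distinct values for the lexicographic monomial valuation, so $\Phi$ has no nontrivial zero. Thus $e$ copies of $\Phi$ in disjoint sets of variables define an anisotropic cone of codimension $e$ with $N=ed^n$.
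\end{Example}

Our main result is that no cone is worse than the one in Example \ref{Ex2}.

\begin{Theorem}\label{TheoremA} Suppose that $K$ is a field of transcendence degree $n$ over an algebraically closed field, and $V\subset\AA^N_K$ is a cone of codimension $e$ which is defined in degree $d$. If $N>ed^n$, then $V$ has a nonzero $K$-rational point.
\end{Theorem}

Only one irreducible component of $V$ is required to have codimension $e$, and this component need not be geometrically irreducible or geometrically reduced.

For any field $K$, let $\beta_K(d)$ be the supremum of $N/\codim V$ over all anisotropic cones $V\subset \AA^N_K$ which are defined in degree $d$. Then $\beta_K(d)=1$ if $K$ is algebraically closed, and Theorem \ref{TheoremA} is a consequence of the following theorem.

\begin{Theorem}\label{TheoremB} Suppose that $K$ is a field. Then
\begin{enumerate}
\item[1)] $\beta_L(d)\le \beta_K(d)$ for every algebraic extension $L$ of $K$.
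\item[2)] $\beta_{K(t)}(d)\le d\beta_K(d)$ and $\beta_{K((t))}(d)\le d\beta_K(d)$.
\end{enumerate}
\end{Theorem}

We prove Theorems \ref{TheoremA} and \ref{TheoremB} in Section \ref{SecA}.

In Example \ref{Ex1}, the components of $V$ are permuted by the Galois group and have only the origin in common. The next theorem says that this kind of obstruction disappears as soon as $N>ed$.

\begin{Theorem}\label{TheoremC} Suppose that $K$ is a perfect field and $V\subset\AA^N_K$ is a cone of codimension $e$ which is defined in degree $d$. If $N>ed$, then $\PP(V)\subset\PP^{N-1}_K$ contains a geometrically integral closed subvariety which is defined over $K$.
\end{Theorem}

\begin{Corollary}\label{CorC}\
\begin{enumerate}
\item[1)] If $K$ has transcendence degree $n$ over a perfect pseudo algebraically closed field, then $\beta_K(d)\le d^{n+1}$.
\item[2)] Given $N$ and $d$, there exists $q_0$ such that for all $q\ge q_0$, every cone in $\AA^N_{\FF_q}$ which is defined in degree $d$ and has codimension $e<N/d$ has a nonzero rational point.
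\end{enumerate}
\end{Corollary}

We prove Theorem \ref{TheoremC} and Corollary \ref{CorC} in Section \ref{SecB}.

For hypersurfaces, the statement of Theorem \ref{TheoremC} goes back to a question of Ax \cite{Ax}. In characteristic zero this question was answered by Koll\'ar \cite{K}, and the answer was refined by Hogadi and Xu \cite{HX}. The methods of these papers, which use resolution of singularities and vanishing theorems, can be adapted to give Theorem \ref{TheoremC} in characteristic zero. Our concern is to allow any number of equations in any characteristic.

Let $\tau_K(d)$ be the supremum of $N/r$ over all systems of $r$ forms in $N$ variables, of positive degrees at most $d$, which have no nontrivial zero over $K$. This is the quantity which is bounded in the classical theorems.

\begin{Theorem}\label{TheoremD} Suppose that $K$ is a perfect field. Then
$$
\tau_K(d)\le\beta_K(d)\le d^2\tau_K(d).
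$$
If $K$ is finite, then $d\le \beta_K(d)\le d^2(d+1)/2$.
\end{Theorem}

We prove Theorem \ref{TheoremD} in Section \ref{SecC}. Our result for small finite fields falls short of the bound suggested by Corollary \ref{CorC}. We do not know if $\beta_{\FF_q}(d)=d$ for every $q$.

The above bounds also show that there are many rational points. By Proposition \ref{PropMany}, the Zariski closure of $V(K)$ in Theorem \ref{TheoremA} has codimension at most $ed^n$, and over a finite field we have
\begin{equation}\label{eqW}
|V(\FF_q)|\ge q^{N-ed^2(d+1)/2}.
\end{equation}

The closest earlier results are for multilinear equations. In that case an estimate of the form (\ref{eqW}) is the comparison of analytic rank and geometric rank, which is due to Chen and Ye \cite{CY1} and to Moshkovitz and Zhu \cite{MZ}. Multilinear varieties over infinite fields are studied in \cite{CY2}. For arbitrary forms over a Brauer field, Bik, Draisma and Snowden \cite{BDS} bound the codimension of the closure of $V(K)$ in terms of the degrees and the number of the equations. In characteristic zero, a smooth variety of codimension $e$ in $\PP^{N-1}$ which is cut out scheme theoretically in degree $d$ is a complete intersection when $N>2ed$ (Bertram, Ein and Lazarsfeld \cite{BEL}), so the difficulty of our problem lies in the singular case.

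The proofs of Theorems \ref{TheoremB} and \ref{TheoremC} rest on one degeneration. Conditions on a polynomial vector $X(t)$ at distinct values of $t$ are independent, so their codimensions add. When these values come together, the conditions become a lower bound on the $t$-adic values of the equations, and the codimension does not go up. The number of equations never enters. In Section \ref{SecB} we use this to construct a substitute for the minimal log canonical center. The construction is modeled on Musta\c{t}\u{a}'s description of the log canonical threshold by jets \cite{Mu}, which was extended to positive characteristic by Zhu \cite{Z}.

\section{Notation and Preliminaries}\label{SecN}

\subsection{Cones} We write $\overline K$ for an algebraic closure of $K$, and we always assume that $N\ge 1$. A cone in $\AA^N_K$ is the zero set of a collection of forms of positive degree. Its codimension is the height of the ideal of these forms, which is the smallest codimension of an irreducible component. The codimension is unchanged by extension of the ground field. Every irreducible component of a cone is a cone, and so contains the origin. An anisotropic cone has positive codimension.

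Replacing a form of degree $j<d$ by its products with all monomials of degree $d-j$ does not change its zero set. Thus a cone which is defined in degree $d$ is the zero set of finitely many forms of degree exactly $d$.

\begin{Lemma}\label{LemmaLin} Suppose that $\phi:\AA^M_K\rightarrow\AA^N_K$ is linear and $Y\subset \AA^N_K$ is a cone. Then $\codim\phi^{-1}(Y)\le\codim Y$.
\end{Lemma}

\begin{proof} We may assume that $K=\overline K$. Let $Y'$ be a component of $Y$ of codimension $c=\codim Y$. The graph of $\phi$ meets $\AA^M\times Y'$ at the origin. By the dimension theorem in $\AA^{M+N}$, the intersection has dimension at least $M-c$.
\end{proof}

\begin{Lemma}\label{LemmaSpec} Suppose that $\mathcal Y\subset \AA^M_{K[[s]]}$ is defined by forms of positive degree with coefficients in $K[[s]]$. Then the codimension of the closed fiber of $\mathcal Y$ is at most the codimension of the generic fiber.
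\end{Lemma}

\begin{proof} Each graded piece $B_i$ of the coordinate ring of $\mathcal Y$ is a finite $K[[s]]$-module, so $\dim_KB_i/sB_i\ge {\rm rank}\,B_i$. The dimensions of the two fibers are the orders of growth of these Hilbert functions.
\end{proof}

\subsection{Arcs} Suppose that $k$ is algebraically closed, and let $\ord$ be the $t$-adic valuation of $k[[t]]$. For $X=(X_1,\ldots,X_N)\in k[[t]]^N$ and an ideal $\mathfrak a$ of $k[x_1,\ldots,x_N]$, define
$$
\nu(X)=\min_i\ord X_i\quad\mbox{and}\quad \nu_{\mathfrak a}(X)=\min\{\ord g(X)\mid g\in\mathfrak a\}.
$$
The second minimum can be computed on generators. We have that $\nu_{\mathfrak a\mathfrak b}=\nu_{\mathfrak a}+\nu_{\mathfrak b}$ and $\nu_{\mathfrak a+\mathfrak b}=\min\{\nu_{\mathfrak a},\nu_{\mathfrak b}\}$, and $\mathfrak a\subset\mathfrak b$ implies $\nu_{\mathfrak a}\ge\nu_{\mathfrak b}$. If $W\subset \AA^N_k$ is a cone with radical ideal $I_W$, we write $\nu_W$ for $\nu_{I_W}$.

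A cylinder is a subset $C$ of $k[[t]]^N$ which is the preimage of a constructible subset of $(k[t]/(t^M))^N=\AA^{NM}_k$ for some $M$. The codimension of this subset does not depend on $M$, and is denoted by $\codim C$. The empty set has codimension $\infty$. The codimension of a finite union of cylinders is the minimum of their codimensions, and
\begin{equation}\label{eqScale}
\codim (t^jC)=Nj+\codim C.
\end{equation}

\subsection{Greenberg's theorem} We will use the following case of Theorem 1 \cite{G}.

\begin{Theorem}\label{TheoremG} Suppose that $K$ is a field and $f_1,\ldots,f_r\in K[[t]][x_1,\ldots,x_N]$. Then there exists $c\ge 1$ such that every $X\in K[[t]]^N$ which satisfies $f_j(X)\equiv 0 \bmod t^c$ for all $j$ is congruent modulo $t$ to a common zero of the $f_j$ in $K[[t]]^N$.
\end{Theorem}

\section{Algebraic and transcendental extensions}\label{SecA}

Suppose that $K$ is a field and $f_1,\ldots,f_r\in K[[t]][x_1,\ldots,x_N]$ are forms of degree $d$. For $M\ge1$, let $X$ be a vector of $N$ polynomials in $t$ of degree less than $M$ with indeterminate coefficients. The coefficients of $1,t,\ldots,t^{M-1}$ in the $f_j(X)$ are forms of degree $d$ over $K$ in these $NM$ indeterminates. Let $J_M\subset\AA_K^{NM}$ be the cone which they define.

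\begin{Lemma}\label{LemmaJet} Suppose that the cone $V\subset\AA^N_{K((t))}$ defined by $f_1,\ldots,f_r$ has codimension $e$. Then $\codim J_M\le eM$.
\end{Lemma}

\begin{proof} Let $P=\prod_{i=1}^M(t-s^i)$ and $B=K[[s,t]]/(P)$. By Weierstrass division, $B$ is a free $K[[s]]$-module with basis $1,t,\ldots,t^{M-1}$. Expanding the $f_j(X)$ in this basis, we obtain forms of degree $d$ over $K[[s]]$. Let $\mathcal Y\subset \AA^{NM}_{K[[s]]}$ be their zero scheme. Since $B/sB=K[t]/(t^M)$, the closed fiber of $\mathcal Y$ is $J_M$.

The roots of $P$ are distinct, so the substitutions $t\mapsto s^i$ induce an isomorphism
$$
B\otimes_{K[[s]]}K((s))\cong \prod_{i=1}^MK((s)).
$$
Thus the generic fiber of $\mathcal Y$ is isomorphic to $V_1\times\cdots\times V_M$, where $V_i$ is the base change of $V$ by the field embedding $K((t))\rightarrow K((s))$ which takes $t$ to $s^i$. Each $V_i$ has codimension $e$, so the generic fiber has codimension $eM$. Now apply Lemma \ref{LemmaSpec}.
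\end{proof}

Suppose that $L$ is a finite extension of $K$ of degree $g$, and $V\subset \AA^N_L$ is defined by forms $f_j$ of degree $d$. Writing the variables and the equations in a basis of $L$ over $K$, we obtain a cone ${\rm Res}(V)\subset\AA_K^{Ng}$ which is defined in degree $d$. For a field $F$ containing $K$, its $F$-points are the common zeros of the $f_j$ in $(L\otimes_KF)^N$.

\begin{Lemma}\label{LemmaRes} Suppose that $L$ is separable over $K$, or is purely inseparable of degree $p$. Then $\codim {\rm Res}(V)\le g\codim V$.
\end{Lemma}

\begin{proof} In the separable case $L\otimes_K\overline K\cong\overline K^g$, and over $\overline K$ the cone ${\rm Res}(V)$ is the product of the $g$ conjugates of $V$.

In the inseparable case $L\otimes_K\overline K\cong\overline K[t]/(t^p)$. Let $\phi:L\rightarrow \overline K[t]/(t^p)$ be the induced ring homomorphism. The field $L$ is separable over $\FF_p$, and so it is formally smooth over $\FF_p$ (Theorem 26.9 \cite{Ma}). Lifting $\phi$ successively modulo the powers of $t$, we obtain a ring homomorphism $\tilde\phi:L\rightarrow\overline K[[t]]$ which reduces to $\phi$. The forms $\tilde\phi(f_j)$ define the base change of $V$ by the field embedding $L\rightarrow \overline K((t))$, which has the same codimension as $V$. The cone $J_p$ of these forms is ${\rm Res}(V)_{\overline K}$, so the conclusion follows from Lemma \ref{LemmaJet}.
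\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremB}] Let $\beta=\beta_K(d)$, which we may assume is finite.

An anisotropic cone over an algebraic extension of $K$ is defined over a finite subextension, and is anisotropic there. A finite extension is a tower of extensions of the two kinds in Lemma \ref{LemmaRes}, so it suffices to prove 1) for these. If $V\subset\AA^N_L$ is anisotropic of codimension $e$, then ${\rm Res}(V)$ is anisotropic of codimension at most $ge$. Thus $Ng\le\beta ge$, which gives 1).

Now let $F$ be $K(t)$ or $K((t))$, and suppose that $V\subset\AA^N_F$ is an anisotropic cone of codimension $e$ which is defined by forms $f_j$ of degree $d$. After clearing denominators, the $f_j$ have coefficients in $K[t]$ or $K[[t]]$ respectively. We claim that there exists $c$ such that for all $m\ge 1$, no nonzero $X\in K[t]^N$ of degree less than $m$ satisfies
\begin{equation}\label{eqCong}
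f_j(X)\equiv 0\bmod t^{dm+c}\mbox{ for all }j.
\end{equation}
If $F=K(t)$, let $c$ be a bound for the degrees of the coefficients of the $f_j$. Then $f_j(X)$ has degree less than $dm+c$, so (\ref{eqCong}) implies that $X\in V(F)$. If $F=K((t))$, let $c$ be as in Theorem \ref{TheoremG}. Write $X=t^iX'$ with $i<m$ and $X'\not\equiv 0\bmod t$. Then (\ref{eqCong}) implies that $f_j(X')\equiv0\bmod t^c$ for all $j$, so that $V$ has a point over $K[[t]]$ which is nonzero modulo $t$. In both cases we contradict the assumption that $V$ is anisotropic, and the claim holds.

Let $Y_m\subset\AA_K^{Nm}$ be the preimage of $J_{dm+c}$ under the inclusion of the space of vectors of degree less than $m$. The cone $Y_m$ is defined in degree $d$, and it is anisotropic by the claim. By Lemmas \ref{LemmaLin} and \ref{LemmaJet}, its codimension is at most $e(dm+c)$. Thus
$$
Nm\le\beta e(dm+c)
$$
for all $m$, and so $N\le d\beta e$.
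\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremA}] Over an algebraically closed field $k$, the only anisotropic cone is the origin, so $\beta_k(d)=1$. Since $K$ is algebraic over a rational function field $k(t_1,\ldots,t_n)$, Theorem \ref{TheoremB} gives $\beta_K(d)\le d^n$.
\end{proof}

\section{Geometrically integral subvarieties}\label{SecB}

In this section $K$ is a perfect field and $k=\overline K$. We need a second form of the degeneration which was used in Lemma \ref{LemmaJet}.

\begin{Lemma}\label{LemmaSub} Suppose that $\mathfrak a_1,\ldots,\mathfrak a_u$ are ideals of $k[x_1,\ldots,x_N]$ which are generated by forms of positive degree. For $\mathbf a=(a_1,\ldots,a_u)\in\ZZ_{\ge0}^u$, let $\gamma(\mathbf a)$ be the codimension of the cylinder
$$
C(\mathbf a)=\{X\in k[[t]]^N\mid \nu_{\mathfrak a_l}(X)\ge a_l\mbox{ for }1\le l\le u\}.
$$
Then $\gamma(\mathbf a+\mathbf b)\le\gamma(\mathbf a)+\gamma(\mathbf b)$.
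\end{Lemma}

\begin{proof} Choose $M\ge 1$ which bounds all of the $a_l$ and $b_l$. Let $X$ be a vector of polynomials of degree less than $2M$ with indeterminate coefficients. For each $l$ and each homogeneous generator $g$ of $\mathfrak a_l$, take the remainder of $g(X)$ on division by the monic polynomial $t^{a_l}(t-s)^{b_l}$. The coefficients of these remainders are forms over $k[[s]]$, which define a scheme $\mathcal Y\subset\AA_{k[[s]]}^{2NM}$. The closed fiber of $\mathcal Y$ is the reduction of $C(\mathbf a+\mathbf b)$ modulo $t^{2M}$.

Over $F=k((s))$, the space of polynomials of degree less than $2M$ maps isomorphically to $F[t]/(t^M)\times F[t]/((t-s)^M)$. Since the generators $g$ have constant coefficients, this identifies the generic fiber of $\mathcal Y$ with the base change to $F$ of the product of the reductions of $C(\mathbf a)$ and $C(\mathbf b)$ modulo $t^M$. Its codimension is $\gamma(\mathbf a)+\gamma(\mathbf b)$, and Lemma \ref{LemmaSpec} applies.
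\end{proof}

Let $V$ satisfy the assumptions of Theorem \ref{TheoremC}. Choose forms of degree exactly $d$ over $K$ which define $V$, and let $I$ be the ideal which they generate in $k[x_1,\ldots,x_N]$. For an integer $a$, set
$$
P(a)=\{X\in k[[t]]^N\mid \nu(X)=0\mbox{ and }\nu_I(X)\ge a\},
$$
and define
$$
\lambda=\inf_{a\ge1}\frac{\codim P(a)}{a}.
$$
Then $\codim P(a)\ge\lambda a$ for all integers $a$.

Let $Z$ be a component of $V_k$ of codimension $e$. Since $N>e$, the set of nonzero smooth points of $Z$ is nonempty. The $k[t]/(t^a)$-valued points of this smooth variety form a set of dimension $(N-e)a$. Thus $\codim P(a)\le ea$, so $\lambda\le e$ and
\begin{equation}\label{eqGap}
N-\lambda d\ge N-ed\ge1.
\end{equation}

For a cone $W\subset\AA^N_k$ and a real number $\epsilon>0$, set
$$
P_W(a,\epsilon)=\{X\in P(a)\mid \nu_W(X)\ge\epsilon a\}
\quad\mbox{and}\quad
\lambda_W(\epsilon)=\inf_{a\ge1}\frac{\codim P_W(a,\epsilon)}{a}.
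$$
We have that $\lambda_W(\epsilon)\ge\lambda$, and that $\lambda_W(\epsilon)$ is nondecreasing in $\epsilon$.

\begin{Definition} The cone $W$ is a center if $\lambda_W(\epsilon)=\lambda$ for some $\epsilon>0$.
\end{Definition}

\begin{Lemma}\label{LemmaCen} The origin is not a center, and $V_k$ is a center. If a union $W_1\cup W_2$ of two cones is a center, then $W_1$ or $W_2$ is a center.
\end{Lemma}

\begin{proof} If $W$ is the origin, then $\nu_W=\nu$, so $P_W(a,\epsilon)$ is empty for $a\ge 1$.

There exists $h\ge1$ such that $I_{V_k}^h\subset I$. Then $h\nu_{V_k}\ge\nu_I$, so $P_{V_k}(a,1/h)=P(a)$.

If $W=W_1\cup W_2$, then $I_{W_1}I_{W_2}\subset I_W$, so $\nu_{W_1}+\nu_{W_2}\ge\nu_W$. Thus
$$
P_W(a,\epsilon)\subset P_{W_1}(a,\epsilon/2)\cup P_{W_2}(a,\epsilon/2),
$$
and $\lambda_W(\epsilon)\ge\min\{\lambda_{W_1}(\epsilon/2),\lambda_{W_2}(\epsilon/2)\}$.
\end{proof}

The following proposition is where (\ref{eqGap}) is used.

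\begin{Proposition}\label{PropInt} Suppose that $W_1$ and $W_2$ are centers. Then $W=W_1\cap W_2$ is a center.
\end{Proposition}

\begin{proof} Choose $\epsilon>0$ such that $\lambda_{W_1}(\epsilon)=\lambda_{W_2}(\epsilon)=\lambda$. Let $\mathfrak b=I_{W_1}+I_{W_2}$. Choose $D\ge1$ and $h\ge 1$ such that $\mathfrak b$ is generated by forms of degree at most $D$ and $I_W^h\subset\mathfrak b$. Suppose that
$$
0<\eta\le\min\left\{\frac1{2d},\frac{\epsilon}{4D}\right\}.
$$
For $i=1,2$ there exists $a_i\ge1$ such that $\codim P_{W_i}(a_i,\epsilon)\le(\lambda+\eta)a_i$. Set $b_i=\lceil\epsilon a_i\rceil$ and $a=a_1a_2$.

We use the notation of Lemma \ref{LemmaSub} for the three ideals $I,I_{W_1},I_{W_2}$. The cylinders $C(a_1,b_1,0)$ and $C(a_2,0,b_2)$ contain $P_{W_1}(a_1,\epsilon)$ and $P_{W_2}(a_2,\epsilon)$ respectively. Thus $C=C(2a,a_2b_1,a_1b_2)$ satisfies
\begin{equation}\label{eqC}
\codim C\le a_2\gamma(a_1,b_1,0)+a_1\gamma(a_2,0,b_2)\le2(\lambda+\eta)a.
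\end{equation}
For all $X\in C$ we have that $\nu_I(X)\ge2a$ and $\nu_{\mathfrak b}(X)\ge\epsilon a$.

The cylinder $t^lk[[t]]^N$ has codimension $Nl$, which exceeds $\codim C$ for large $l$. Hence there exists $j\ge0$ such that $\{X\in C\mid\nu(X)=j\}$ has the same codimension as $C$. Write this set as $t^jC'$, where $C'$ is a cylinder, and let $a'=2a-dj$. For $X'\in C'$ we have
\begin{equation}\label{eqDiv}
\nu(X')=0,\qquad \nu_I(X')\ge a',\qquad \nu_{\mathfrak b}(X')\ge\epsilon a-Dj.
\end{equation}
In particular $C'\subset P(a')$. By (\ref{eqScale}) and (\ref{eqC}),
\begin{equation}\label{eqTwo}
\lambda(2a-dj)\le\codim C'\le2(\lambda+\eta)a-Nj.
\end{equation}
Thus $(N-\lambda d)j\le2\eta a$, and so $j\le2\eta a$ by (\ref{eqGap}). Our choice of $\eta$ now gives
$$
a\le a'\le2a\quad\mbox{and}\quad Dj\le\epsilon a/2.
$$
By (\ref{eqDiv}), every $X'\in C'$ satisfies $h\nu_W(X')\ge\nu_{\mathfrak b}(X')\ge\epsilon a/2\ge\epsilon a'/4$. Hence $C'\subset P_W(a',\epsilon/(4h))$. Since $Nj\ge\lambda dj$, the second inequality in (\ref{eqTwo}) gives
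$$
\codim C'\le\lambda a'+2\eta a\le(\lambda+2\eta)a'.
$$
Therefore $\lambda_W(\epsilon/(4h))\le\lambda+2\eta$. The numbers $\epsilon$ and $h$ do not depend on $\eta$, which is arbitrarily small, so $W$ is a center.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremC}] Centers exist by Lemma \ref{LemmaCen}, so there is a minimal center $W$. By Proposition \ref{PropInt}, $W$ is contained in every center, so it is unique and $W\subset V_k$. By Lemma \ref{LemmaCen}, $W$ is irreducible and is not the origin.

The Galois group of $k$ over $K$ acts on $k[[t]]^N$ through the coefficients. This action preserves $\nu$ and codimensions of cylinders, and it preserves $\nu_I$ since $I$ is generated by forms over $K$. Thus it permutes the centers, and so it takes $W$ to itself. Since $K$ is perfect, the integral variety $\PP(W)$ is the base change of a closed subvariety of $\PP(V)$.
\end{proof}

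\begin{proof}[Proof of Corollary \ref{CorC}] Over a pseudo algebraically closed field $F$, every geometrically integral variety has a rational point. If $F$ is also perfect, then $\beta_F(d)\le d$ by Theorem \ref{TheoremC}. Statement 1) now follows from Theorem \ref{TheoremB}.

Suppose that 2) fails for some $N$ and $d$. Then there exist $e<N/d$, prime powers $q_i\rightarrow\infty$ and anisotropic cones $V_i\subset\AA^N_{\FF_{q_i}}$ of codimension $e$, each defined by $r=\binom{N+d-1}{d}$ forms of degree $d$. A nonprincipal ultraproduct $F$ of the $\FF_{q_i}$ is perfect and pseudo algebraically closed \cite{Ax}. The equations of the $V_i$ determine $r$ forms over $F$, which define an anisotropic cone $V$. By semicontinuity of the fiber dimension of a projective morphism, the condition that $r$ forms of degree $d$ define a cone of codimension at most $e$ is given by polynomial equations over $\ZZ$ in their coefficients. Thus $\codim V\le e$, in contradiction to $\beta_F(d)\le d$.
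\end{proof}

\section{Arbitrary perfect fields}\label{SecC}

Over a general field we find, inside of the space of polynomial solutions, a cone which is defined by few equations. There are two steps. The first is an expansion of the equations at a smooth point. Arguments at a smooth point are used to compare notions of rank by Cohen and Moshkovitz \cite{CM} and by Kazhdan, Lampert and Polishchuk \cite{KLP}. The second step is a descent from a finite extension by polynomial interpolation, which is an idea used for tensors in \cite{CY1} and \cite{MZ}.

\begin{Lemma}\label{LemmaTay} Suppose that forms $f_1,\ldots,f_r$ of degree $d$ over an algebraically closed field $k$ define a cone of codimension $e$. Then there exist forms $h_{il}$ of degree $l$ (possibly zero), for $1\le i\le e$ and $1\le l\le d$, such that every $f_j$ is in the ideal generated by the $h_{il}$.
\end{Lemma}

\begin{proof} Let $Z$ be a component of codimension $e$, and let $z$ be a smooth point of $Z$. The ideal of $Z$ is generated in the local ring of $\AA^N_k$ at $z$ by polynomials $h_1,\ldots,h_e$. Expand $h_i(z+x)=\sum_{l\ge1}h_{il}(x)$, where $h_{il}$ is homogeneous of degree $l$. Since $f_j$ vanishes on $Z$, there exist $b_{ij}\in k[[x_1,\ldots,x_N]]$ such that
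$$
f_j(z+x)=\sum_{i=1}^eb_{ij}(x)h_i(z+x).
$$
The homogeneous part of degree $d$ of the left side is $f_j(x)$. That of the right side is in the ideal generated by the $h_{il}$ with $l\le d$.
\end{proof}

\begin{Proposition}\label{PropDesc} Suppose that $K$ is a perfect field and $V\subset\AA^N_K$ is an anisotropic cone of codimension $e$ which is defined in degree $d$. Then there exist $g\ge1$ and a system of forms over $K$ in $Ng$ variables which has no nontrivial zero over $K$, and which consists of at most $edg$ forms of degree $l$ for each $l$ with $1\le l\le d$.
\end{Proposition}

\begin{proof} Let $f_1,\ldots,f_r$ be forms of degree $d$ which define $V$. Apply Lemma \ref{LemmaTay} over $\overline K$. There is a finite extension $E$ of $K$ such that the $h_{il}$ have coefficients in $E$, and the $f_j$ are in the ideal of $E[x_1,\ldots,x_N]$ which they generate. Since $K$ is perfect, $E\cong K[t]/(Q)$ where $Q$ is a separable irreducible polynomial. Let $g=\deg Q$ and
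$$
A=K[t]/(Q^d).
$$
By Hensel's lemma $Q$ has a root in $A$, so the $K$-algebra structure of $A$ extends to an $E$-algebra structure.

Let $X$ be a vector of $N$ polynomials in $t$ of degree less than $g$, whose $Ng$ coefficients are to be found in $K$. Since $\dim_KA=dg$, the equation $h_{il}(X)=0$ in $A$ is equivalent to the vanishing of $dg$ forms of degree $l$ over $K$ in these coefficients. We take these forms for all $i$ and $l$.

Suppose that they have a nontrivial zero $X$. Then $f_j(X)=0$ in $A$ for all $j$. As $f_j(X)\in K[t]$ has degree less than $dg$, it is the zero polynomial. The coefficient of the lowest power of $t$ which occurs in $X$ is then a nonzero point of $V(K)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremD}] The inequality $\tau_K(d)\le\beta_K(d)$ follows from Krull's height theorem. With the notation of Proposition \ref{PropDesc}, we have that $Ng\le\tau_K(d)ed^2g$, and so $\beta_K(d)\le d^2\tau_K(d)$.

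Suppose that $K$ is finite. By Chevalley's theorem \cite{Ch}, the number of variables in a system of forms with no nontrivial zero is at most the sum of their degrees. Thus $Ng\le edg(1+2+\cdots+d)$, which is the stated upper bound. The lower bound is given by Example \ref{Ex1}.
\end{proof}

We conclude with the statement on the abundance of rational points which was used in the introduction.

\begin{Proposition}\label{PropMany} Suppose that $K$ is a field with $\beta_K(d)<\infty$, and $V\subset\AA^N_K$ is a cone of codimension $e$ which is defined in degree $d$. Then there exists a subspace $L\subset K^N$ of dimension $c\le e\beta_K(d)$ such that $V(K)+L=K^N$. In particular,
\begin{enumerate}
\item[1)] If $K$ is infinite, then the Zariski closure of $V(K)$ has codimension at most $e\beta_K(d)$.
\item[2)] If $K=\FF_q$, then $|V(K)|\ge q^{N-e\beta_K(d)}$.
\end{enumerate}
\end{Proposition}

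\begin{proof} Let $L$ be a subspace which is maximal among those such that $L\cap V(K)=\{0\}$, and let $c=\dim L$. If $c>0$, then $V\cap L$ is an anisotropic cone in $L$, of codimension at most $e$ by Lemma \ref{LemmaLin}. Thus $c\le e\beta_K(d)$.

Suppose that $v\in K^N\setminus L$. By maximality, $V(K)$ contains a nonzero point $\alpha v+w$ with $\alpha\in K$ and $w\in L$. We must have $\alpha\ne0$, and then $v+\alpha^{-1}w\in V(K)$. Hence $V(K)$ maps onto $K^N/L\cong K^{N-c}$, from which 1) and 2) follow.
\end{proof}

\end{document}
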